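\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb,indentfirst,enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Imag}{Im}
\def\dbar{\overline{\partial}}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\TT{\mathbb T}
\def\cS{\mathcal S}
\def\cT{\mathcal T}
\def\cA{\mathcal A}
\def\cN{\mathcal N}

\begin{document}
\title{\bf Gleason's problem and point derivations on bounded symmetric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\renewcommand{\thefootnote}{\fnsymbol{footnote}}
\footnotetext{Keywords. Gleason's problem, bounded holomorphic function, Cartan classical domain, point derivation, uniform estimate. Mathematics Subject Classification. Primary 32A38; Secondary 32M15, 46J15, 32W05.}

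\begin{abstract}
We show that Gleason's problem has a negative answer, for both $H^\infty(\Omega)$ and $A(\Omega)$, at every point of every bounded symmetric domain $\Omega$ with an irreducible factor of rank at least three. The unit ball of $3\times3$ matrices is an example. More strongly, at each interior point there is a bounded point derivation of $H^\infty(\Omega)$ onto $\ell^\infty/c_0$. Hence there are bounded point derivations which are not directional derivatives, and the maximal ideal of the point is not countably generated even as a closed ideal. We also prove that Gleason's problem on a bounded symmetric domain can be solved by bounded linear operators if and only if the domain is a product of balls.
\end{abstract}

\section{Introduction}

Division of bounded holomorphic functions was one of the first applications of uniform estimates for the Cauchy--Riemann equation. Let $\Omega\subset\mathbb C^n$ be a bounded domain. Let $H^\infty(\Omega)$ be the algebra of bounded holomorphic functions on $\Omega$, and let $A(\Omega)$ be the subalgebra of functions continuous on $\overline\Omega$. Gleason's problem at $p\in\Omega$ asks whether every $F$ in one of these algebras can be written as
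\begin{equation}\label{gleason}
F(z)-F(p)=\sum_{j=1}^n (z_j-p_j)\,g_j(z)
\end{equation}
with $g_1,\dots,g_n$ in the same algebra. A weaker form asks only whether the maximal ideal of $p$ is finitely generated. The problem goes back to Gleason \cite{Gl64}, who proved that the spectrum of a commutative Banach algebra is an analytic variety near any finitely generated maximal ideal.

\bigskip

Leibenson (see \cite{He71}) solved the problem on convex domains with $C^2$ boundary by showing that one can take
\begin{equation}\label{leibenson}
g_j(z)=\int_0^1\frac{\partial F}{\partial z_j}\big(p+s(z-p)\big)\,ds .
\end{equation}
Strictly pseudoconvex domains were treated by Henkin \cite{He71}, Kerzman and Nagel \cite{KN71}, Lieb \cite{Li70} and \O vrelid \cite{Ov71}. Pseudoconvex domains in $\mathbb C^2$ with real-analytic or finite type boundary were treated by Forn\ae ss and \O vrelid \cite{FO83} and Noell \cite{No85}. Grang\'e \cite{Gr86} extended Leibenson's theorem for $H^\infty$ to convex domains with $C^{1+\epsilon}$ boundary, and found a convex $C^1$ domain on which the particular solution \eqref{leibenson} can be unbounded. Lemmers and Wiegerinck \cite{LW02} replaced convexity by linear convexity. For general pseudoconvex domains there are counterexamples, due to Backlund and F\"allstr\"om \cite{BF98}. See Zhu \cite{Zh88} for the Bergman and Bloch spaces.

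\bigskip

A bounded symmetric domain is homogeneous and has a circled convex realization, which we always use. Apart from the ball its boundary is not $C^1$, so the theorems above do not apply. On the polydisc \eqref{gleason} is elementary, and uniform estimates for $\dbar$ were obtained by Li \cite{Li22} and Yuan \cite{Yu22}. For the Cartan classical domains of higher rank, the question of uniform estimates was posed by Henkin and Leiterer \cite[p.~200]{HL84}. Dong, Li and Treuer \cite{DLT23} proved sharp pointwise estimates for the canonical solution on these domains when the datum is bounded in the Bergman metric. They found that in rank two it can grow like a negative power of the boundary distance. Their work leads one to ask whether the classical consequences of uniform estimates survive in higher rank. We show that the most basic one does not.

\begin{theorem}\label{main}
Let $\Omega$ be a bounded symmetric domain with an irreducible factor of rank at least three, and let $p\in\Omega$. Then there is a bounded linear surjection $D:H^\infty(\Omega)\to\ell^\infty/c_0$ such that
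$$
D(fg)=f(p)\,Dg+g(p)\,Df,\qquad f,g\in H^\infty(\Omega).
$$
\end{theorem}

Write $M_p=\{f\in H^\infty(\Omega):f(p)=0\}$. By Theorem \ref{main}, the cotangent space $M_p/\overline{M_p^2}$ is not separable. On the ball and the polydisc it has dimension $n$.

\begin{theorem}\label{cor}
Let $\Omega$ and $p$ be as in Theorem \ref{main}.
\begin{enumerate}[label=(\roman*)]
\item There is a nonzero bounded point derivation $H^\infty(\Omega)\to\mathbb C$ at $p$ which vanishes on $A(\Omega)$.
\item No countably generated ideal of $H^\infty(\Omega)$ has norm closure $M_p$.
\item The ideal $M_p\cap A(\Omega)$ of $A(\Omega)$ is not finitely generated.
\end{enumerate}
In particular, Gleason's problem at $p$ has a negative answer in both algebras.
\end{theorem}

For solutions which depend linearly on $F$, as \eqref{leibenson} does, we obtain a complete classification.

\begin{theorem}\label{linear}
Let $\Omega\subset\mathbb C^n$ be a bounded symmetric domain, and let $B$ be $H^\infty(\Omega)$ or $A(\Omega)$. There are bounded linear operators $T_j:B\to B$ with $F-F(0)=\sum_{j=1}^n z_jT_jF$ for all $F\in B$ if and only if $\Omega$ is a product of balls.
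\end{theorem}

\noindent{\bf Remarks.}
\begin{enumerate}[label=(\roman*)]
\item Theorems \ref{main} and \ref{cor} apply to I$(m,n)$ with $3\le m\le n$, to II$(n)$ with $n\ge3$, to III$(n)$ with $n\ge6$, and to the exceptional domain of dimension $27$. The smallest example is II$(3)\subset\mathbb C^6$, the unit ball of symmetric $3\times3$ matrices.

\item By Cauchy's estimate, the functions \eqref{leibenson} are $O(\log (C/\delta_\Omega(z)))$ when $F$ is bounded, where $\delta_\Omega$ is the boundary distance. So the obstruction is at most logarithmic, and it cannot be detected through power growth.

\item If $\dbar$ can be solved with uniform estimates for $(0,q)$-forms for all $1\le q\le n$, then the Koszul complex gives \eqref{gleason} in $H^\infty$ (see \cite{Ho67,KN71,Ov71}). On the domains of Theorem \ref{main}, uniform estimates therefore fail in at least one degree.

\item Du \cite{Du26} recently disproved uniform estimates on pseudoconvex domains of finite type, and Pan, Wang and Yu \cite{PWY26} gave corona counterexamples on the ball and the polydisc. Our phenomenon is different from the latter, since \eqref{gleason} is solvable on those two domains.

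\item When the largest rank of an irreducible factor is exactly two, we rule out linear solution operators only. Whether \eqref{gleason} is solvable there remains open.
\end{enumerate}

The proof uses two classical devices, Riesz products and the splitting of a product into two paraproducts \cite{Bo81}. On the Siegel upper half-space we construct a bounded function which is a sum of $N$ differences of waves with frequencies $\alpha_k,\beta_k$ of rank one. We also construct a positive weight concentrated where all these differences nearly vanish. Consider the functional which averages the coefficients at $\alpha_1,\dots,\alpha_N$. It is close to $1$ on our function. On a product of two functions vanishing at the base point it can be computed against the weight, and orthogonality makes it $O(N^{-1/2})$. Rank three enters through one elementary fact: if $a,b,y\in\R^3$ are linearly independent, then the quadratic form $(a\cdot x)(b\cdot x)$ is indefinite on $y^\perp$.

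\bigskip

Section 2 reduces the problems to the Siegel upper half-space. Section 3 constructs the frequencies and the bounded sum. Section 4 contains the Key Estimate, from which Theorems \ref{main} and \ref{cor} are deduced in Section 5. Theorem \ref{linear} is proved in Section 6.

\section{Tube domains and retractions}

Let $\cS_r$ be the space of real symmetric $r\times r$ matrices, and let
$$
\cT_r=\{Z=X+iY:\ X,Y\in\cS_r,\ Y>0\}
$$
be the Siegel upper half-space, which is biholomorphic to II$(r)$. We write $\tau$ for the transpose and $\|Z\|$ for the operator norm. For $\xi\in\cS_r$ put
$$
e_\xi(Z)=\exp\big(i\Tr(\xi Z)\big).
$$
If $\xi\ge0$, then $|e_\xi|\le1$ on $\overline{\cT_r}=\{Y\ge0\}$. Let $\cA_r$ be the algebra of bounded continuous functions on $\overline{\cT_r}$ which are holomorphic in $\cT_r$.

Suppose $G\in\cA_r$, $Z\in\overline{\cT_r}$ and $H\ge0$. Then $s\mapsto G(Z+sH)$ is bounded and holomorphic in the upper half-plane, and continuous on its closure. Hence
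\begin{equation}\label{poisson}
G(Z+iH)=\int_\R G(Z+sH)P(s)\,ds,\qquad P(s)=\frac1{\pi(1+s^2)} .
\end{equation}
In particular $\|G\|_\infty=\sup_{\cS_r}|G|$. Since $\cT_r$ contains the ball $\|Z-iI\|<1$, the Schwarz lemma gives
\begin{equation}\label{schwarz}
|G(Z)-G(iI)|\le 2\|G\|_\infty\|Z-iI\|
\end{equation}
for $G\in H^\infty(\cT_r)$ and $Z\in\cT_r$. If $G\in\cA_r$, this holds on $\overline{\cT_r}$.

\begin{pro}\label{retract}
Let $r\in\{2,3\}$, and let $\Omega$ be a bounded symmetric domain with an irreducible factor of rank at least $r$. Then there are holomorphic maps $\iota:\cT_r\to\Omega$ and $R:\Omega\to\cT_r$ such that $R\circ\iota$ is the identity, $\iota(iI)=0$, and $\iota$ extends continuously to $\overline{\cT_r}$.
\end{pro}

\begin{proof}
We use the standard structure theory in \cite{Lo77,FK94}. After projecting onto a factor we may assume that $\Omega$ is irreducible. Choose a tripotent $e$ of rank $r$. The Peirce projection onto the Peirce $2$-space of $e$ is contractive. It retracts $\Omega$ onto an irreducible domain of tube type and rank $r$. That domain is the image, under the Cayley transform $z\mapsto(z-ie)(z+ie)^{-1}$, of the tube over the symmetric cone of a simple Euclidean Jordan algebra $V$ with rank $r$ and unit $e$. The Cayley transform is continuous on the closed tube.

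If $r=3$, then $V$ consists of the Hermitian $3\times3$ matrices over $\R$, $\mathbb C$, $\mathbb H$ or $\mathbb O$. If $r=2$, it is a spin factor of dimension at least three. In each case $\cS_r$ is a unital subalgebra of $V$, so $\cT_r$ lies in the tube of $V$. Let $\Pi:V\to\cS_r$ be the orthogonal projection for the trace form. If $y$ is in the open cone of $V$, and $x\in\cS_r$ is nonzero and positive semidefinite, then $(\Pi y,x)=(y,x)>0$. Thus $\Pi y>0$, and the complexification of $\Pi$ retracts the tube of $V$ onto $\cT_r$. Composing these maps gives $\iota$ and $R$.
\end{proof}

The next lemma says that frequencies far from the positive cone are negligible. Let $\Sigma=\{X+iY: X\in\cS_3,\ 0\le Y\le I\}$.

\begin{lem}\label{decay}
Let $\psi\in L^1(\cS_3)$, and let $\xi(t)\in\cS_3$ satisfy $y^\tau\xi(t)y\to-\infty$ as $t\to\infty$ for some unit vector $y$. Then
$$
\int_{\cS_3}G\,e_{-\xi(t)}\,\psi\,dX\to0,
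$$
uniformly for $G$ continuous on $\Sigma$, holomorphic in its interior, and bounded by $1$.
\end{lem}

\begin{proof}
By density we may assume that $\widehat\psi\in C_c^\infty$. Then $\psi$ is entire and rapidly decreasing in $X$, locally uniformly in $Y$. For each $X$, the function $s\mapsto G(X+syy^\tau)$ is holomorphic for $0<\Imag s<1$, being the bounded limit of $G(X+syy^\tau+i\sigma I)$ as $\sigma\to0^+$. By Cauchy's theorem on the lines parallel to $yy^\tau$, we may replace $X$ by $X+\frac i2yy^\tau$ in the integrand. The integral is therefore at most $\exp(\frac12y^\tau\xi(t)y)\int|\psi(X+\frac i2yy^\tau)|\,dX$ in modulus.
\end{proof}

\section{Frequencies and cut-off functions}

Fix $N\ge2$ and $O_1,\dots,O_N\in SO(3)$. Let $u_k$ and $v_k$ be the first two columns of $O_k$. We call them the \emph{directions of index $k$}. We say that $(O_1,\dots,O_N)$ is \emph{generic} if any three of these $2N$ vectors are linearly independent. Generic tuples are dense, because each of the determinants involved is a nonzero real-analytic function on the connected manifold $SO(3)^N$. In this section the tuple is generic.

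\subsection{The group of frequencies}

Our frequencies depend polynomially on a large real parameter $t$. Let $\mathcal P=t\,\cS_3[t]$ be the group of $\cS_3$-valued polynomials without constant term. For $a,b\in\R^3$ put $a\odot b=ab^\tau+ba^\tau$. For a direction $a$ and $\xi\in\mathcal P$, let $\xi|_a$ be the polynomial obtained by restricting the coefficients of $\xi$, as quadratic forms, to the plane $a^\perp$. Set
$$
\cN_a=\{\xi\in\mathcal P:\ \xi|_a=0\}=\{a\odot b(t):\ b\in t\,\R^3[t]\}.
$$
A quadratic form is \emph{indefinite} if it takes both positive and negative values. A subgroup of $\mathcal P$ is \emph{admissible for $a$} if, for each of its elements $\xi$, the polynomial $\xi|_a$ is zero or has an indefinite leading coefficient.

\begin{lem}\label{group}
There are finitely generated groups $0=L_1\subset L_2\subset\dots\subset L_{N+1}=L\subset\mathcal P$, integers $2\le d_1<\dots<d_N$, and for each direction $a$ of index $k$ a finite set $E_a\subset L_k\cap\cN_a$, such that the following hold with
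$$
\alpha_k=t^{d_k}u_ku_k^\tau,\qquad\beta_k=t^{d_k}v_kv_k^\tau,\qquad\delta_k=\alpha_k-\beta_k .
$$
\begin{enumerate}[label=(\alph*)]
\item $\delta_k\in L_{k+1}$, and $2\deg\lambda+2\le d_k$ for all $\lambda\in L_k$. Every element of $L$ of degree at most $d_k$ lies in $L_k+\Z\delta_k$.
\item Every nonzero element of $L$ has an indefinite leading coefficient.
\item $L_k$ is admissible for $u_k$ and for $v_k$.
\item If $\gamma\in\{\delta_k\}\cup E_{u_k}\cup E_{v_k}$, and $a,b,c$ are distinct directions of index greater than $k$, then $\gamma\in E_a+E_b+E_c$.
\end{enumerate}
\end{lem}

\begin{proof}
We enlarge a group $\Gamma$ in finitely many steps, starting with $\Gamma=0$ and with all $E_a$ empty. In each step, every new element of the group will have an indefinite leading coefficient and larger degree than all old elements. At the start of stage $k$, the group will be admissible for all directions of index at least $k$.

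At stage $k$ put $L_k=\Gamma$, choose $d_k\ge2$ with $d_k\ge2\deg\lambda+2$ for all $\lambda\in L_k$, and adjoin $\delta_k$. The leading coefficient of a new element is a nonzero multiple of $u_ku_k^\tau-v_kv_k^\tau$. This form is indefinite. It remains indefinite on $y^\perp$ for any direction $y$ of index greater than $k$, because $u_k$ and $v_k$ define independent linear forms on $y^\perp$. So the new group is admissible for all such $y$.

Next, for each $\gamma$ and each triple $a,b,c$ as in (d) in turn, we take the following step. Note that $\gamma$ belongs to the current group $\Gamma$. Since $a,b,c$ is a basis of $\R^3$, we can write $\gamma=\gamma_a+\gamma_b+\gamma_c$, where $\gamma_a\in\cN_a$, $\gamma_b\in\cN_b$ and $\gamma_c\in\cN_c$ have degree at most $\deg\gamma$. Take $q$ larger than all degrees in $\Gamma$, and define
\begin{align*}
\eta_a&=\gamma_a+t^{q}\,a\odot b-t^{q+2}\,c\odot a\ \in\cN_a,\\
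\eta_b&=\gamma_b+t^{q+1}\,b\odot c-t^{q}\,a\odot b\ \in\cN_b,\\
\eta_c&=\gamma_c+t^{q+2}\,c\odot a-t^{q+1}\,b\odot c\ \in\cN_c .
\end{align*}
Their sum is $\gamma$. Adjoin them to $\Gamma$, and add them to $E_a$, $E_b$ and $E_c$, respectively. An element of the enlarged group has the form $\xi=\lambda+j_a\eta_a+j_b\eta_b+j_c\eta_c$ with $\lambda\in\Gamma$ and integers $j_a,j_b,j_c$. Modulo terms of degree less than $q$, it equals
$$
(j_a-j_b)\,t^q\,a\odot b+(j_b-j_c)\,t^{q+1}\,b\odot c+(j_c-j_a)\,t^{q+2}\,c\odot a .
$$
If $j_a=j_b=j_c$, then $\xi\in\Gamma$. Otherwise $\deg\xi\ge q$, and the leading coefficient of $\xi$ is a nonzero multiple of $a\odot b$, $b\odot c$ or $c\odot a$. It is indefinite on $\R^3$, and also on $y^\perp$ for every direction $y\notin\{a,b,c\}$.

Now take $y=a$. If $j_b\ne j_c$, then the leading coefficient of $\xi|_a$ is a nonzero multiple of the restriction of $b\odot c$ to $a^\perp$, which is indefinite. If $j_b=j_c$, then $\xi|_a=(\lambda+j_b\gamma)|_a$, and $\lambda+j_b\gamma\in\Gamma$. The cases $y=b$ and $y=c$ are the same. Thus the enlarged group is admissible for all directions of index greater than $k$.

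This completes stage $k$. The sets $E_{u_k}$ and $E_{v_k}$ change only before stage $k$. Properties (a)--(d) follow.
\end{proof}

\subsection{A bounded sum}

The group $L$ is free abelian of finite rank, so its dual group $\TT$ is a torus. We give $\TT$ its Haar probability measure. For a trigonometric polynomial $Q(x)=\sum_{\lambda\in L}\widehat Q(\lambda)x(\lambda)$ on $\TT$, put
$$
Q^t(Z)=\sum_{\lambda\in L}\widehat Q(\lambda)\,e_{\lambda(t)}(Z).
$$
For real $X$, the number $Q^t(X)$ is the value of $Q$ at the character $\lambda\mapsto e_{\lambda(t)}(X)$. So pointwise inequalities on $\TT$ pass to $\cS_3$. From now on we write $e_\xi$ for $e_{\xi(t)}$ when $\xi\in\mathcal P$. If $\psi\in L^1(\cS_3)$, the Riemann--Lebesgue lemma shows that, as $t\to\infty$,
\begin{equation}\label{RL}
\int e_\xi\,\psi\,dX\to0\quad(0\ne\xi\in\mathcal P),\qquad\int Q^t\psi\,dX\to\int_\TT Q\cdot\int\psi\,dX .
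\end{equation}

\begin{lem}\label{cutoff}
For each direction $a$ of index $k$ there is a trigonometric polynomial $Q_a$ on $\TT$, with spectrum in $L_k\cap\cN_a$ and with nonnegative Fourier coefficients of sum $1$, such that $0\le Q_a\le1$ and
\begin{equation}\label{nine}
\sum_{k=1}^N\big|Q_{u_k}(x)-\overline{x(\delta_k)}\,Q_{v_k}(x)\big|\le9,\qquad x\in\TT .
\end{equation}
\end{lem}

\begin{proof}
For $a$ of index $k$ put
$$
s_a(x)=\max_{\eta\in E_a}|x(\eta)-1|,\qquad Q_a(x)=\prod_{\eta\in E_a}\Big(\frac{1+\operatorname{Re}x(\eta)}2\Big)^{\nu_k},
$$
with $s_a=0$ and $Q_a=1$ if $E_a$ is empty. We choose the positive integers $\nu_k$ and numbers $1=r_1\ge r_2\ge\dots>0$ inductively. Given $r_k$, take $\nu_k$ so large that $Q_a\le1/N$ where $s_a\ge r_k$, for both directions $a$ of index $k$. Then take $r_{k+1}\le\min(r_k,1/(3N))$ so small that $Q_a\ge1-1/N$ where $s_a\le3r_{k+1}$, for the same two directions.

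Only \eqref{nine} needs proof. Fix $x$, and call $k$ \emph{active} if $s_a(x)<r_k$ for some direction $a$ of index $k$. If $k$ is not active, the $k$-th term of \eqref{nine} is at most $2/N$. Suppose that there are three active indices greater than $k$. They provide distinct directions $a,b,c$ with $s_a(x),s_b(x),s_c(x)<r_{k+1}$. By Lemma \ref{group}(d),
$$
|x(\gamma)-1|\le3r_{k+1}\qquad\text{for all }\gamma\in\{\delta_k\}\cup E_{u_k}\cup E_{v_k}.
$$
Hence $Q_{u_k}(x)$, $Q_{v_k}(x)$ and $x(\delta_k)$ are all within $1/N$ of $1$, and the $k$-th term is at most $3/N$. At most three indices remain, and each contributes at most $2$.
\end{proof}

Define the entire functions
\begin{equation}\label{Gk}
G_{k,t}=e_{I/t}\,\big(Q_{u_k}^te_{\alpha_k}-Q_{v_k}^te_{\beta_k}\big).
\end{equation}
By \eqref{nine}, $\sum_k|G_{k,t}|\le9$ on $\cS_3$. The factor $e_{I/t}$ moves their frequencies into the positive cone. Indeed, let $a$ be a unit vector, and let $b\in\R^3[t]$ satisfy $2\deg b+2\le d$. Then
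$$
t^daa^\tau+a\odot b=t^d(a+t^{-d}b)(a+t^{-d}b)^\tau-t^{-d}bb^\tau ,
$$
and the last term is $O(t^{-2})$. So, for $d\geq 2$,
\begin{equation}\label{positive}
t^daa^\tau+a\odot b+I/t\ \text{ is positive definite for large $t$, and its trace tends to }\infty .
\end{equation}
By Lemma \ref{group}(a), all frequencies of $G_{k,t}$ have this form.

\section{Approximate derivations}

In this section and the next, $C$ denotes a numerical constant which may change from line to line. Integrals with respect to $dX$ are over $\cS_3$.

\begin{theorem}[Key Estimate]\label{key}
Let $0<\epsilon\le1/4$. For all sufficiently large $t$ there are $F_t\in\cA_3$ and $\psi_t\in L^1(\cS_3)$ such that the following hold, with $\Lambda_t(G)=\int G\psi_t\,dX$.
\begin{enumerate}[label=(\roman*)]
\item $\|F_t\|_\infty\le72$, and $|F_t(X)|\le72\epsilon$ whenever $X\in\cS_3$ and $x_{12}\notin(\epsilon,4\epsilon)$. For each $\sigma>0$, $F_t\to0$ uniformly on $\{Y\ge\sigma I\}$ as $t\to\infty$.
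\item $\|\psi_t\|_1\le2$, and $\Lambda_t(G)\to0$ as $t\to\infty$ for each fixed $G\in\cA_3$.
\item $|\Lambda_t(F_t)-1|\le C\epsilon$.
\item $|\Lambda_t(fg)|\le C\epsilon\|f\|_\infty\|g\|_\infty$ for all $f,g\in\cA_3$ with $f(iI)=g(iI)=0$.
\end{enumerate}
\end{theorem}

\subsection{The construction, and the proof of (i)--(iii)}

Choose a trigonometric polynomial $\chi$ on $\R$, of large period, such that $0\le\chi\le1$,
$$
\chi\ge1-\epsilon\ \text{ on }[2\epsilon,3\epsilon],\qquad\chi\le\epsilon\ \text{ on }[-1/\epsilon,1/\epsilon]\setminus(3\epsilon/2,7\epsilon/2).
$$
Let $X'$ denote the off-diagonal part of $X$. Choose a probability density $\rho(X')$ supported where $2\epsilon\le x_{12}\le3\epsilon$ and $|x_{13}|,|x_{23}|\le\epsilon$. On its support $\|X'\|\le5\epsilon$. Put
$$
\varphi(X)=P(x_{11})P(x_{22})P(x_{33})\,\rho(X').
$$
Fix $N\ge\epsilon^{-2}$. Choose a generic tuple $(O_1,\dots,O_N)$ so close to $(I,\dots,I)$ that, with $\varphi_k(X)=\varphi(O_k^\tau XO_k)$,
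\begin{equation}\label{close}
\|\varphi_k-\varphi\|_1\le\epsilon,\qquad|u_k^\tau Xv_k-x_{12}|<\epsilon/2\quad\text{for }\|X\|\le1/\epsilon .
\end{equation}
Apply Lemmas \ref{group} and \ref{cutoff}. Each $Q_a$ equals $1$ at the identity of $\TT$. So a product of Fej\'er kernels of high degree gives a trigonometric polynomial $W$ on $\TT$ with
$$
W\ge0,\qquad\int_\TT W=1,\qquad\int_\TT WQ_{u_k}\ge1-\epsilon\quad(1\le k\le N).
$$
All these objects are now fixed, and only $t$ varies.

Let $U_k$ be the part of the Fourier series of $W$ with frequencies in the subgroup $L_k\cap\cN_{u_k}$. It is the average of the translates of $W$ over the annihilator of this subgroup. Hence $U_k\ge0$ and $\int_\TT U_k=1$. Let $h(Z)=(2i)^3/\det(Z+iI)$. Then $h\in\cA_3$, $h(iI)=1$, and $|h(X)|\le8/\max(1,\|X\|)$ on $\cS_3$. Define
\begin{gather*}
F_t(Z)=h(Z)\sum_{k=1}^N\chi(u_k^\tau Zv_k)\,G_{k,t}(Z),\\
\Lambda_{k,t}(G)=\int G\,e_{-\alpha_k}U_k^t\,\varphi_k\,dX,\qquad\Lambda_t=\frac1N\sum_{k=1}^N\Lambda_{k,t}.
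\end{gather*}
These functionals make sense for all bounded measurable $G$ on $\cS_3$.

The frequencies of $\chi(u_k^\tau Zv_k)$ are fixed multiples of $u_k\odot v_k$. So $F_t/h$ is a finite sum of exponentials, with coefficients independent of $t$ and with frequencies as in \eqref{positive}. Therefore $F_t\in\cA_3$ for large $t$, and $F_t\to0$ uniformly on $\{Y\ge\sigma I\}$. On $\cS_3$ we have
$$
|F_t(X)|\le9\,|h(X)|\max_k\chi(u_k^\tau Xv_k)\le72 .
$$
If $\|X\|\ge1/\epsilon$, then $|h(X)|\le8\epsilon$. If $\|X\|\le1/\epsilon$ and $x_{12}\notin(\epsilon,4\epsilon)$, then the maximum is at most $\epsilon$ by \eqref{close}. This proves (i). Statement (ii) follows from \eqref{RL}, since $U_k\ge0$ and $\alpha_k\notin L$.

For (iii) we compute the limit of $\Lambda_{k,t}(F_t)$ by \eqref{RL}. The factor $e_{I/t}$ may be dropped by dominated convergence. If $l\ne k$, then $\alpha_l-\alpha_k$ and $\beta_l-\alpha_k$ have semidefinite leading coefficients, so they are not in $L$. Also $\beta_k-\alpha_k\notin L_k$. Thus only the term with $Q_{u_k}^te_{\alpha_k}$ survives, and
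\begin{align*}
\lim_{t\to\infty}\Lambda_{k,t}(F_t)&=\int_\TT Q_{u_k}U_k\cdot\int h(X)\chi(u_k^\tau Xv_k)\varphi_k(X)\,dX\\
&=\int_\TT Q_{u_k}W\cdot\int h(iI+X')\chi(x_{12})\rho(X')\,dX' .
\end{align*}
Here we used that $Q_{u_k}$ has spectrum in $L_k\cap\cN_{u_k}$, that $h$ is invariant under orthogonal conjugation, and \eqref{poisson} in the three diagonal variables. Both factors are $1+O(\epsilon)$, the second by \eqref{schwarz}. This proves (iii).

\subsection{The estimate for products}

We prove (iv). Let $f,g\in\cA_3$ be bounded by $1$ and vanish at $iI$. Below, $o(1)$ denotes a quantity which tends to zero as $t\to\infty$, \emph{uniformly in $f$ and $g$}. Put $m_k=t^{d_k}$. In Steps 1--3 we fix $k$, and $z_{jl}=x_{jl}+iy_{jl}$ denote the entries of $O_k^\tau ZO_k$. In these coordinates $\varphi_k$ has the same expression as $\varphi$, and
$$
e_{\alpha_k}=e^{im_kz_{11}},\qquad e_{\beta_k}=e^{im_kz_{22}} .
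$$
Moreover, $e_\lambda$ is independent of $z_{22},z_{33}$ if $\lambda\in\cN_{u_k}$, and independent of $z_{11},z_{33}$ if $\lambda\in\cN_{v_k}$.

\medskip
\noindent\emph{Step 1. The Poisson formula.}
Let $\pi_k$ be the affine map which replaces $z_{22}$ and $z_{33}$ by $i$, and write $G^\flat=G\circ\pi_k$. If $Z\in\Sigma$, then $\Imag\pi_k(Z)\ge\Imag Z$. So for $G\in\cA_3$ the function $G^\flat$ is bounded and continuous on $\Sigma$, and holomorphic in its interior. When the other entries are real, it is also bounded and holomorphic in the half-plane $\Imag z_{11}>0$. By \eqref{poisson} in $x_{22}$ and $x_{33}$,
\begin{equation}\label{flat}
\Lambda_{k,t}(qG)=\Lambda_{k,t}(qG^\flat)
\end{equation}
whenever $G\in\cA_3$ and $q$ is a bounded function independent of $x_{22}$ and $x_{33}$.

\medskip
\noindent\emph{Step 2. Splitting the product.}
Let $\mathsf t_s$ be the translation $z_{11}\mapsto z_{11}+s/m_k$, acting on functions. For $\theta\in C_c^\infty(\R)$, write $\theta(\sigma)=\int\kappa_\theta(s)e^{i\sigma s}ds$ and put
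$$
K_\theta q=\int_\R(\mathsf t_sq)\,\kappa_\theta(s)\,ds .
$$
On each line parallel to the $x_{11}$-axis, $K_\theta$ is the Fourier multiplier with symbol $\theta$ in the variable $m_kx_{11}$. In this step, the spectrum of a function refers to that variable.

Suppose that $\psi\in L^1(\cS_3)$ is fixed, and that $B_t$ are uniformly bounded functions on $\cS_3$ with $\|\nabla B_t\|_\infty=o(m_k)$. A change of variables and the continuity of translation in $L^1$ give, for each $s$,
\begin{equation}\label{shift}
\int(\mathsf t_sq)\,e_{-\alpha_k}B_t\psi\,dX=e^{is}\int q\,e_{-\alpha_k}B_t\psi\,dX+o(1),
\end{equation}
uniformly for $q$ in a bounded subset of $L^\infty$. The error is also bounded uniformly in $s$ and $t$. Hence, by dominated convergence,
\begin{equation}\label{symbol}
\int(K_\theta q)\,e_{-\alpha_k}B_t\psi\,dX=\theta(1)\int q\,e_{-\alpha_k}B_t\psi\,dX+o(1).
\end{equation}
By Lemma \ref{group}(a), these formulas apply to $B_t=U_k^t$ and $\psi=\varphi_k$, that is, to $\Lambda_{k,t}$.

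Fix once and for all $\theta,\theta_0\in C_c^\infty(\R)$ such that
\begin{gather*}
\theta=1\text{ on }[-1,\tfrac13],\qquad\theta=0\text{ on }[\tfrac23,\infty),\qquad\theta(\sigma)+\theta(1-\sigma)=1\text{ on }[-1,2],\\
\theta_0(1)=1,\qquad\operatorname{supp}\theta_0\subset(\tfrac23,2).
\end{gather*}
Let $\theta^*(\sigma)=\theta(1-\sigma)$. Apply \eqref{shift} to $q=g^\flat\cdot\mathsf t_{-s}f^\flat$ and integrate against $\kappa_\theta$. This gives
$$
\Lambda_{k,t}(f^\flat\,K_\theta g^\flat)=\Lambda_{k,t}(g^\flat\,K_{\theta^*}f^\flat)+o(1).
$$
The functions $f^\flat$ and $g^\flat$ have spectrum in $[0,\infty)$. Therefore $w=f^\flat-K_\theta f^\flat-K_{\theta^*}f^\flat$ has spectrum in $[2,\infty)$. So does $wg^\flat$, because the bounded functions with spectrum in $[0,\infty)$ form an algebra. Thus $K_{\theta_0}(wg^\flat)=0$, and \eqref{symbol} shows that $\Lambda_{k,t}(wg^\flat)=o(1)$. Put
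$$
f_k=K_\theta f^\flat,\qquad g_k=K_\theta g^\flat .
$$
These functions are bounded by $C$, are independent of $z_{22}$ and $z_{33}$, and have the continuity and holomorphy properties listed in Step 1. We have proved that $\Lambda_{k,t}(f^\flat g^\flat)=\Lambda_{k,t}(f_kg^\flat)+\Lambda_{k,t}(g_kf^\flat)+o(1)$. By \eqref{flat},
\begin{equation}\label{para}
\Lambda_{k,t}(fg)=\Lambda_{k,t}(f_k\,g)+\Lambda_{k,t}(g_k\,f)+o(1).
\end{equation}

\medskip
\noindent\emph{Step 3. Passing to a common weight.}
We claim that
\begin{equation}\label{common}
\Big|\Lambda_{k,t}(f_k\,g)-\int g\,f_k\,e_{-\alpha_k}W^t\varphi\,dX\Big|\le C\epsilon+o(1).
\end{equation}
By \eqref{RL} and \eqref{close}, $\int|\varphi_k-\varphi|W^t\,dX\le\epsilon+o(1)$. So it suffices to prove the claim with $\varphi_k$ in place of $\varphi$.

The function $e_{-\alpha_k}W^t$ is a finite sum of terms $\widehat W(\lambda)e_{-(\alpha_k-\lambda)}$. Call $\lambda$ \emph{negligible} if $y^\tau(\alpha_k-\lambda)(t)\,y\to-\infty$ for some unit vector $y$. By Lemma \ref{decay}, such a term contributes $o(1)$. If $\deg\lambda>d_k$, then $\lambda$ is negligible by Lemma \ref{group}(b). Otherwise $\lambda=j\delta_k+\lambda'$ with $j\in\Z$ and $\lambda'\in L_k$, and
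$$
\alpha_k-\lambda=(1-j)\alpha_k+j\beta_k-\lambda' .
$$
If $j>1$ or $j<0$, then $\lambda$ is negligible, with $y=u_k$ or $y=v_k$, respectively. If $j=0$, then $(\alpha_k-\lambda)|_{u_k}=-\lambda'|_{u_k}$. By Lemma \ref{group}(c), $\lambda$ is then negligible unless $\lambda'\in\cN_{u_k}$. Likewise, if $j=1$, then $\lambda$ is negligible unless $\lambda'\in\cN_{v_k}$. Consequently
\begin{equation}\label{alias}
\int gf_k\,e_{-\alpha_k}W^t\varphi_k\,dX=\Lambda_{k,t}(f_kg)+\int gf_k\,e_{-\beta_k}V_k^t\varphi_k\,dX+o(1),
\end{equation}
where $V_k$ is the part of the Fourier series of $\overline{x(\delta_k)}W(x)$ with frequencies in $L_k\cap\cN_{v_k}$. It is an average of translates of that function, so $|V_k|\le\widetilde V_k$, where the trigonometric polynomial $\widetilde V_k$ is the corresponding average of $W$. By \eqref{RL}, $\int|V_k^t|\varphi_k\,dX\le1+o(1)$.

In the last integral of \eqref{alias}, the factor $e_{-\beta_k}V_k^t$ is independent of $x_{11}$, and $gf_k$ is bounded and holomorphic for $\Imag z_{11}>0$. By the Poisson formula we may set $z_{11}=i$ in $gf_k$. Then $f_k$ is the integral against $\kappa_\theta(s)\,ds$ of values of $f$ at points with diagonal entries $i+s/m_k$, $i$, $i$ and off-diagonal part $X'$. Since $f(iI)=0$, it follows from \eqref{schwarz} that
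$$
|f_k|\le2\int_\R\big(\|X'\|+|s|/m_k\big)|\kappa_\theta(s)|\,ds\le C\epsilon+o(1)
$$
at these points, for $X'$ in the support of $\rho$. So this integral is at most $C\epsilon+o(1)$ in modulus, and \eqref{common} is proved.

\medskip
\noindent\emph{Step 4. Orthogonality.}
Put $q_k=f_ke_{-\alpha_k}$. We first show that
\begin{equation}\label{gradient}
|q_k|\le C,\qquad|\nabla q_k|\le Cm_k\qquad\text{on }\cS_3 .
\end{equation}
The kernel $\kappa_\theta$ is entire and rapidly decreasing in horizontal strips. By Cauchy's theorem,
$$
f_k(X)=\int_\R f\Big(\pi_k(X)+\frac{s+i}{m_k}u_ku_k^\tau\Big)\kappa_\theta(s+i)\,ds .
$$
The argument of $f$ has imaginary part at least $I/m_k$. Cauchy's estimate now gives \eqref{gradient}.

Next let $k<l$ and $\lambda\in L$. We show that
\begin{equation}\label{orth}
J:=\int q_l\,\overline{q_k}\,e_\lambda\,\varphi\,dX=o(1).
\end{equation}
By Lemma \ref{group}(a), there are three cases.

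Suppose that $\deg\lambda>d_l$. Translate $X$ by $H=\pi\lambda(t)/\Tr(\lambda(t)^2)$, which is $o(1/m_l)$. This changes the sign of $e_\lambda$. It changes $q_l\overline{q_k}$ by $o(1)$ uniformly, by \eqref{gradient}, and it changes $\varphi$ by $o(1)$ in $L^1$. Hence $J=-J+o(1)$.

Suppose that $\lambda=j\delta_l+\lambda'$ with $j\ne0$ and $\lambda'\in L_l$. Translate $X$ by $H=\pi v_lv_l^\tau/(jm_l)$. This leaves $q_l$ unchanged and changes the sign of $e_{j\delta_l}$. The gradient of $\overline{q_k}e_{\lambda'}$ is $o(m_l)$, so again $J=-J+o(1)$.

Finally, suppose that $\lambda\in L_l$. Use \eqref{symbol} for the index $l$ and the symbol $\theta_0$, with $q=f_l$, $B_t=\overline{q_k}e_\lambda$ and $\psi=\varphi$. Since $\theta_0\theta=0$, we have $K_{\theta_0}f_l=0$, and so $J=o(1)$. This proves \eqref{orth}.

Summing \eqref{orth} over the finite spectrum of $W$, and using $\int W^t\varphi\,dX\to1$, we obtain
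$$
\int\Big|\frac1N\sum_{k=1}^Nq_k\Big|^2W^t\varphi\,dX\le\frac CN+o(1).
$$
Now average \eqref{common} over $k$, and apply the Cauchy--Schwarz inequality for the positive measure $W^t\varphi\,dX$. This gives
$$
\Big|\frac1N\sum_{k=1}^N\Lambda_{k,t}(f_k\,g)\Big|\le CN^{-1/2}+C\epsilon+o(1).
$$
The same holds with $f$ and $g$ interchanged. Since $N\ge\epsilon^{-2}$, statement (iv) follows from \eqref{para}. The proof of Theorem \ref{key} is complete. \qed

\section{Point derivations and maximal ideals}

\begin{proof}[Proof of Theorem \ref{main}]
We first work on $\cT_3$ with base point $iI$. Let $\epsilon_j=4^{-j}$ and $\sigma_0=1$. We construct functions $\Phi_j\in\cA_3$, numbers $\sigma_j>0$ and functionals $D_j$ by induction on $j\ge1$.

Apply Theorem \ref{key} with $\epsilon=\epsilon_j$. Take $t$ so large that its conclusions hold and, with $\Phi_j=F_t$,
$$
|\Phi_j|\le\epsilon_j\ \text{ on }\{Y\ge\sigma_{j-1}I\},\qquad|\Lambda_t(1)|+\sum_{l<j}|\Lambda_t(\Phi_l)|\le\epsilon_j .
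$$
For $f\in H^\infty(\cT_3)$ define $D_jf=\Lambda_t\big(f(\cdot+i\sigma_jI)\big)$. Here $0<\sigma_j\le\min(\sigma_{j-1},\epsilon_j)$ is chosen, by dominated convergence, so that
$$
\sum_{l\le j}|D_j\Phi_l-\Lambda_t(\Phi_l)|\le\epsilon_j .
$$
Then $\|D_j\|\le2$ and $|D_j1|\le\epsilon_j$. For $l>j$ we have $\sigma_j\ge\sigma_{l-1}$, so $|D_j\Phi_l|\le2\epsilon_l$. Therefore
\begin{equation}\label{biorth}
|D_j\Phi_j-1|+\sum_{l\ne j}|D_j\Phi_l|\le C\epsilon_j .
\end{equation}

Let $f,g\in H^\infty(\cT_3)$ vanish at $iI$. Their translates by $i\sigma_jI$ belong to $\cA_3$. By \eqref{schwarz}, the values of these translates at $iI$ are at most $2\epsilon_j\|f\|_\infty$ and $2\epsilon_j\|g\|_\infty$ in modulus. Subtracting these values and using Theorem \ref{key}(iv), we find that $|D_j(fg)|\le C\epsilon_j\|f\|_\infty\|g\|_\infty$. Define $Df$ to be the class of the sequence $(D_jf)$ in $\ell^\infty/c_0$. Then $D$ is bounded, and it annihilates the constants and all products of two functions vanishing at $iI$. So it is a point derivation at $iI$.

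To see that $D$ is onto, let $b=(b_j)\in\ell^\infty$. The series $\Phi=\sum b_j\Phi_j$ converges locally uniformly on $\cT_3$. The intervals $(\epsilon_j,4\epsilon_j)$ are disjoint, so Theorem \ref{key}(i) gives
$$
\sum_j|\Phi_j|\le72+72\sum_j\epsilon_j=96\qquad\text{on }\cS_3 .
$$
By \eqref{poisson}, the partial sums of $\Phi$ are bounded by $96\|b\|_\infty$ on $\cT_3$. Hence $\Phi\in H^\infty(\cT_3)$. The series converges uniformly on $\{Y=\sigma_jI\}$, so $D_j$ can be applied term by term. By \eqref{biorth}, $D_j\Phi-b_j\to0$. Thus $D\Phi$ is the class of $b$.

For general $\Omega$ we may assume that $p=0$, by homogeneity. Take $\iota$ and $R$ from Proposition \ref{retract} with $r=3$. The homomorphism $f\mapsto f\circ\iota$ maps $H^\infty(\Omega)$ onto $H^\infty(\cT_3)$, since $G\mapsto G\circ R$ is a right inverse. So $f\mapsto D(f\circ\iota)$ has the required properties.
\end{proof}

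\begin{proof}[Proof of Theorem \ref{cor}]
(i) The image under $D$ of the polynomials lies in the span of $Dz_1,\dots,Dz_n$. So does $D(A(\Omega))$, since the polynomials are dense in $A(\Omega)$ for a bounded convex domain. Compose $D$ with a nonzero bounded functional on $\ell^\infty/c_0$ which annihilates this span.

(ii) Let $f_1,f_2,\ldots\in M_p$. Since $D(f_jg)=g(p)Df_j$, the closed ideal generated by the $f_j$ is mapped by $D$ into a separable space. But $D(M_p)=\ell^\infty/c_0$ is not separable.

(iii) Suppose that $f_1,\dots,f_q$ generate $M_p\cap A(\Omega)$. By the open mapping theorem there is a constant $C_0$ such that each $G$ in this ideal equals $\sum f_jg_j$ with $\|g_j\|_\infty\le C_0\|G\|_\infty$. Given $F\in M_p$, apply this to $G(z)=F(p+s(z-p))$ with $0<s<1$, and let $s\to1$. By Montel's theorem, $F=\sum f_jg_j$ with $g_j\in H^\infty(\Omega)$. This contradicts (ii).
\end{proof}

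\section{Linear solution operators}

We now prove Theorem \ref{linear}. The irreducible bounded symmetric domains of rank one are the balls, so there are two cases.

\subsection{Products of balls}

This case is due to Leibenson, and we recall the argument. On the unit ball let $g=(g_j)$ be given by \eqref{leibenson} with $p=0$. Then $\sum z_jg_j(z)=F(z)-F(0)$. If $w$ is a unit vector orthogonal to $z$, Cauchy's estimate gives
$$
\Big|\sum_jw_jg_j(z)\Big|\le\|F\|_\infty\int_0^1(1-s^2)^{-1/2}\,ds .
$$
So $|g(z)|\le C\|F\|_\infty$ for $|z|\ge1/2$, and hence everywhere by the maximum principle. On a product of balls, with variables $z^1,\dots,z^m$, write
$$
F-F(0)=\sum_{l=1}^m\big[F(0,\dots,0,z^l,\dots,z^m)-F(0,\dots,0,z^{l+1},\dots,z^m)\big]
$$
and apply \eqref{leibenson} to the $l$-th term in the variable $z^l$. The resulting operators are bounded on $H^\infty(\Omega)$. They preserve polynomials, and therefore preserve $A(\Omega)$.

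\subsection{Domains with a factor of higher rank}

Suppose that $\Omega$ has an irreducible factor of rank at least two and that the operators $T_j$ exist. We may assume that $B=H^\infty(\Omega)$. Indeed, operators on $A(\Omega)$ yield operators on $H^\infty(\Omega)$ by taking the locally uniform limit of $T_j(F(s\,\cdot))$ along an ultrafilter as $s\to1^-$.

Take $\iota$ and $R$ from Proposition \ref{retract} with $r=2$. Put $f_j=z_j\circ\iota$ and $S_jG=(T_j(G\circ R))\circ\iota$. Then $f_j\in\cA_2$, $f_j(iI)=0$, the operators $S_j$ are bounded on $H^\infty(\cT_2)$, and
\begin{equation}\label{division}
G-G(iI)=\sum_jf_j\,S_jG .
\end{equation}
From now on $C$ depends only on $n$ and on the norms of the $f_j$ and the $S_j$. Integrals are over $\cS_2$.

Fix $\epsilon>0$ and $N\ge2$. Let $\varphi(X)=P(x_{11})P(x_{22})\rho(x_{12})$, where $\rho$ is a probability density supported in $[-\epsilon,\epsilon]$. For $O\in SO(2)$ let $\varphi_O(X)=\varphi(O^\tau XO)$, and let $\pi_O$ be the map which replaces the $(2,2)$ entry of $O^\tau ZO$ by $i$. The functions
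$$
\psi_{j,O}=(f_j\circ\pi_O)\,\varphi_O\in L^1(\cS_2)
$$
depend continuously on $O$. Choose a neighborhood $\mathcal U$ of $I$ on which $\|\psi_{j,O}-\psi_{j,I}\|_1\le\epsilon$ for all $j$.

Write $a'\in\R^2$ for the first two coordinates of $a\in\R^3$. Choose a generic tuple $(O_1,\dots,O_N)$ so close to $(I,\dots,I)$ that each $u_k'$ is a multiple of the first column of some element of $\mathcal U$, and each $v_k'$ is a multiple of the second column of some element of $\mathcal U$. Restrict the functions \eqref{Gk} to the upper left block:
$$
G(Z)=\sum_{k=1}^NG_{k,t}\begin{pmatrix}Z&0\\0&0\end{pmatrix}=\sum_\xi c_\xi\,e_\xi(Z).
$$
We do not combine terms. For large $t$, each $\xi$ is positive definite by \eqref{positive}, and $\Tr\xi\to\infty$. So $\|G\|_\infty\le9$ on $\cT_2$. Write $\xi=\xi_0+I/t$. Terms of the \emph{first kind} come from $Q_{u_k}$ and have $\xi_0\in u_k'\odot\R^2$. Their coefficients are nonnegative and have sum $N$. Terms of the \emph{second kind} come from $Q_{v_k}$ and have $\xi_0\in v_k'\odot\R^2$. Their coefficients are nonpositive and have sum $-N$.

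For $\sigma>0$ define
$$
\mu(\xi)=\sum_j\int(S_je_\xi)(X+i\sigma I)\,e_{-\xi}(X)\,\psi_{j,I}(X)\,dX .
$$
By linearity, $\sum_\xi c_\xi e_{-\xi}(X)S_je_\xi=S_j\big(G(\cdot-X)\big)$ for each $X\in\cS_2$. Therefore
\begin{equation}\label{upper}
\Big|\sum_\xi c_\xi\,\mu(\xi)\Big|\le C .
\end{equation}
To evaluate $\mu(\xi)$, let $O\in\mathcal U$ be the rotation attached to the vector $u_k'$ or $v_k'$ of this term, and use the entries of $O^\tau ZO$ as coordinates. For large $t$, replacing $e_{-\xi}\psi_{j,I}$ by $e_{-\xi_0}\psi_{j,O}$ changes $\mu(\xi)$ by at most $C\epsilon$, uniformly in $\sigma$.

For a term of the first kind, $e_{-\xi_0}$ is independent of $x_{22}$. By \eqref{poisson}, we may then replace $f_j\circ\pi_O$ by $f_j$ without changing the integral. By \eqref{division} and dominated convergence, the resulting sum over $j$ tends to
$$
\int\big(e_\xi-e_\xi(iI)\big)e_{-\xi_0}\,\varphi_O\,dX
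$$
as $\sigma\to0$. This integral tends to $1$ as $t\to\infty$.

For a term of the second kind, $e_{-\xi_0}$ is independent of $x_{11}$. By the Poisson formula we may set $x_{11}=i$ in the product $(S_je_\xi)(X+i\sigma I)\,f_j(\pi_O(X))$. Then $f_j$ is evaluated within distance $\epsilon$ of $iI$, and the integral is at most $C\epsilon$ in modulus by \eqref{schwarz}.

Take $t$ large and then $\sigma$ small. We obtain $|\mu(\xi)-1|\le C\epsilon$ for all terms of the first kind, and $|\mu(\xi)|\le C\epsilon$ for all terms of the second kind. With \eqref{upper} this gives $N(1-C\epsilon)\le C$, which is false for small $\epsilon$ and large $N$. This proves Theorem \ref{linear}. \qed

\end{document}
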